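\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremmain}{Main Theorem}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\cP{{\mathcal P}}
\def\cR{{\mathcal R}}
\def\cG{{\mathcal G}}
\def\Pol{\mathit{Pol}}
\def\fix{\mathrm{fix}}

\begin{document}
\title[Monotonicity of entropy for real polynomials]{Monotonicity of entropy for real polynomials with arbitrary critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bruin and van Strien proved that the isentropes, or level sets of topological entropy, of real polynomial interval maps with only real critical points are connected. We remove the assumption on the critical points, as conjectured by Tresser. We also prove that isentropes in the compactified parameter space have the \v Cech cohomology of a point. The conjecture that they are contractible is false: infinitely many cubic isentropes are not path connected.
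\end{abstract}
\maketitle

\section{Introduction and Statement of Results.}

Let $I=[-1,1]$. The topological entropy $h(f)$ of a piecewise monotone map $f\colon I\to I$ is the exponential growth rate of the number of laps of its iterates. In the quadratic family it is a monotone function of the parameter, see \cite{MT}. For families with several parameters, Milnor proposed that monotonicity should mean connectedness of the level sets of $h$, the \emph{isentropes}.

His conjecture concerned the space $P^b_\epsilon$ of polynomials of degree $b+1$ which preserve $I$ and $\partial I$, have $b$ distinct critical points in $(-1,1)$, and have orientation $\epsilon=\pm1$ on the first lap. Milnor \& Tresser \cite{MTr} proved it for $b=2$, and Bruin \& van Strien \cite{BS} for all $b$. Kozlovski \cite{K} found a shorter proof. It also covers degenerate critical points and compositions of polynomials with real critical points. In general degree, both proofs depend on the rigidity theorem of \cite{KSS}.

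Two stronger conjectures are stated in \cite[Section 1.1]{BS}, and both are recorded as open in \cite{K}.
\begin{quote}
{\bf Tresser's conjecture.} Isentropes remain connected when the critical points are not required to be real.

\smallskip
\noindent{\bf The contractibility conjecture.} Every isentrope in $P^b_\epsilon$ is contractible.
\end{quote}
We prove the first and disprove the second.

Fix $d\ge3$ and signs $\epsilon,\epsilon',\sigma\in\{\pm1\}$. Let $\Pol$ be the set of real polynomials $f$ of degree $d$, with leading coefficient of sign $\sigma$, such that
$$f(I)\subset I,\qquad f(-1)=-\epsilon,\qquad f(1)=\epsilon'.$$
Nothing is assumed about the critical points. These convex sets are the connected components of the spaces in Tresser's conjecture. The conjecture has to be read on one component at a time, since for instance cubics of both signs near the identity have zero entropy. The closure $\cP$ of $\Pol$ is the compact convex set obtained by letting the coefficient of degree $d$ vanish.

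We call a compact space \emph{acyclic} if it has the integral \v Cech cohomology of a point. Such a space is in particular connected.

\begin{theoremmain}
For all $d,\epsilon,\epsilon',\sigma$ the following hold.
\begin{enumerate}
\item For every $h_0$, the isentrope $\{f\in\Pol: h(f)=h_0\}$ is connected.
\item For every compact interval $J$, possibly a point, the set $\{f\in\cP: h(f)\in J\}$ is empty or acyclic.
\end{enumerate}
\end{theoremmain}

Let $\cR\subset\cP$ consist of the maps in $\Pol$ all of whose critical points lie in $I$, together with the constant map if $\cP$ contains one. For suitable $\epsilon'$ and $\sigma$, this is the closure of $P^{d-1}_\epsilon$. In this classical family, too, connectedness can be strengthened.

\begin{theorema}
For every compact interval $J$, the set $\{f\in\cR:h(f)\in J\}$ is empty or acyclic. For every $h_0$, the set $\{f\in\cR:h(f)>h_0\}$ is empty or contractible.
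\end{theorema}

In neither theorem can acyclicity of isentropes be replaced by contractibility, or even by path connectedness.

\begin{theoremb}
For $n\ge3$, let $s_n$ be the solution in $(2,\infty)$ of $s^n(s-2)=2(s-1)$. The isentrope $\{f\in P^2_{-}:h(f)=\log s_n\}$ is not path connected. Hence it is neither contractible nor locally connected.
\end{theoremb}

Our proofs use neither density of hyperbolicity nor the connectedness theorems quoted above.

\subsection{Related results and some questions}

Milnor \& Tresser showed that cubic isentropes are cellular, and asked whether isentropes in any degree are contractible or cellular. Theorem B answers the first question. Theorem A gives the cohomological part of the second. We do not prove cellularity in higher degree, for which one would also have to control fundamental groups. Nor do we give non-contractible isentropes in $P^b_\epsilon$ for $b\ge3$.

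Isentropes that are not locally connected were constructed in \cite{BS2}, following an idea of Friedman \& Tresser \cite{FT} for circle maps. The theorem there is stated for $b\ge4$, and the method does not reach cubics. Our examples also come from a saddle-node, but we compare the passages of two critical orbits through it. Such comparisons belong to the theory of parabolic implosion of Douady and Lavaurs. See \cite{EY} for an application to the real cubic connectedness locus.

\section{Strategy of the Proof, organization of the paper and notation}

\subsection{The main steps}
The main tool is a version of Thurston's pullback iteration \cite{DH,MS} in which only some periodic orbits are marked. The unmarked critical values, real or not, are carried along by Teichm\"uller maps. We prove in Section~\ref{sec:pull} that this iteration converges. It reduces the topology of the set of polynomials with a given periodic pattern to an interpolation problem without dynamics, which is handled by Section~\ref{sec:values}. These sets of polynomials are real analogues of Epstein's deformation spaces. The complex spaces can be disconnected \cite{HK,FKS}, and our proof of convergence uses the real line in an essential way.

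From \cite{MTr} we take two ideas. Entropy is determined by the orientation reversing cycles, and their number changes only at maps with a superattracting cycle. In Section~\ref{sec:R} we mark orientation reversing cycles and obtain Theorem A. In Section~\ref{sec:main} we mark superattracting cycles and show that the maps outside $\cR$ contribute no cohomology. Section~\ref{sec:cubic} proves Theorem B.

\subsection{Cohomology}
We write $H^*$ for integral \v Cech cohomology and $H^*_c$ for its version with compact supports. A locally compact metrizable space $Y$ is \emph{null} if $H^*_c(Y)=0$. We use the following standard facts \cite[Chapter II]{Br}.
\begin{itemize}
\item If $F\subset Y$ is closed and two of $Y$, $F$, $Y\setminus F$ are null, so is the third. A clopen subset of a null space is null. Every product $Y\times[0,1)$ is null.
\item If two open sets and their intersection are null, so is their union. An increasing union of null open sets is null.
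\item For a compact pair, $H^*(Y,F)=H^*_c(Y\setminus F)$. This group is a homotopy invariant of the pair, and it turns decreasing intersections into direct limits.
\item The cohomology of a compact set is the direct limit of that of its neighbourhoods.
\end{itemize}

\subsection{Entropy}
The function $h$ is continuous on $\cP$: it is lower semicontinuous by \cite[Chapter 4]{ALM} and upper semicontinuous by \cite{Y}. For $f\in\cP$ put
$$\nu_k(f)=\#\{z\in I: f^k(z)=z,\ (f^k)'(z)<0\}.$$
The points counted here lie in $(-1,1)$. Let $M(f)<\infty$ be the number of points in $(-1,1)$ on superattracting cycles. The next lemma is a form of a result in \cite[Section 4]{MTr}.

\begin{lemma}\label{lem:neg}
We have $h(f)=\limsup\frac1k\log^+\nu_k(f)$. In particular, if $\nu_k(f)-\nu_k(g)$ is bounded above, then $h(f)\le h(g)$.
\end{lemma}
\begin{proof}
Each lap of $f^k$ contributes at most one point to $\nu_k(f)$, which gives one inequality. Suppose $h(f)>0$. By Misiurewicz's theorem \cite[Section 4.3]{ALM}, along a sequence $k\to\infty$ the map $f^k$ has a horseshoe with $r_k$ intervals, where $\frac1k\log r_k\to h(f)$. Then $f^k-\mathrm{id}$ changes sign from positive to negative at least $r_k/2-2$ times. At these fixed points $(f^k)'\le1$. By Fatou's theorem $f$ has finitely many non-repelling cycles, so all but a bounded number of these points have $(f^k)'<0$.
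\end{proof}

\section{Polynomials with prescribed critical values}\label{sec:values}

The following is a weighted form of a classical fact, see \cite{Da} and the appendix by Douady \& Sentenac to \cite{MTr}.

\begin{lemma}\label{lem:weight}
Let $w$ be a polynomial which is positive on $(-1,1)$, and let $m_1,\dots,m_k\ge1$ be integers. For $a>0$ and $-1=c_0<c_1<\dots<c_{k+1}=1$ put
$$L_l=a\int_{c_l}^{c_{l+1}}w(z)\prod_{i=1}^k|z-c_i|^{m_i}\,dz,\qquad 0\le l\le k.$$
Then $(a,c)\mapsto(L_0,\dots,L_k)$ is a diffeomorphism onto $(0,\infty)^{k+1}$. Its inverse depends continuously on $w$.
\end{lemma}
\begin{proof}
Along a non-zero tangent vector, the derivative of $aw\prod(z-c_i)^{m_i}$ is $w\prod(z-c_i)^{m_i-1}\cdot r$, where $r$ is a non-zero polynomial of degree at most $k$. If all $L_l$ were stationary, $r$ would vanish in each of the $k+1$ intervals $(c_l,c_{l+1})$. So the map is a local diffeomorphism.

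The quotient $a^{-1}\sum L_l$ is bounded away from $0$ and $\infty$, and $L_l\le Ca(c_{l+1}-c_l)$. So the map is proper. It is therefore a covering of a simply connected space by a connected one, and hence bijective. The last assertion follows from the implicit function theorem.
\end{proof}

\subsection{The complement of $\cR$}
Let $f\in\cP$ be non-constant, with critical points $c_1<\dots<c_k$ in $(-1,1)$. Put $c_0=-1$ and $c_{k+1}=1$, and let $m_l\ge0$ be the order of $f'$ at $c_l$. We call $(m_0,\dots,m_{k+1})$ the \emph{type} of $f$. Then
$$f'(z)=\pm a\,u(z)\prod_{l=0}^{k+1}(z-c_l)^{m_l},$$
where $a>0$, $u(0)=1$, $u>0$ on $I$, and $\deg u\le m:=d-1-\sum m_l$. The sign is determined by the type, because $\epsilon f'>0$ just to the right of $-1$. We have $f\in\cR$ exactly when $m=0$.

Suppose $m\ge1$. The condition on the coefficient of degree $d$ of $f$ is a weak sign condition on the coefficient of degree $m$ of $u$. So the set $\mathcal U$ of permitted $u$ is the intersection of an open convex set with a closed half-space, whose boundary contains the point $u\equiv1$. Thus
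\begin{equation}\label{eq:half}
\mathcal U\cong\R^{m-1}\times[0,1).
\end{equation}

The condition $f(I)\subset I$ involves only the values $v=(f(c_1),\dots,f(c_k))$. By Lemma~\ref{lem:weight}, $f\mapsto(v,u)$ is therefore a homeomorphism from the set of maps of the given type onto the product of a set of value vectors with $\mathcal U$. Denote its inverse by $f_{v,u}$. On $I$ we have
\begin{equation}\label{eq:chi}
f_{v,u}=f_{v,1}\circ\chi_{v,u},
\end{equation}
where $\chi_{v,u}$ is the increasing homeomorphism of $I$, defined lap by lap, which matches the critical points. It depends continuously on $(v,u)$.

\subsection{The space $\cR$}
Define $\eta_\pm\in\{0,1\}$ by $(-1)^{\eta_+}=\sigma\epsilon'$ and $(-1)^{\eta_-}=\sigma\epsilon(-1)^{d-1}$. Put $b=d-1-\eta_--\eta_+\ge0$, so that $\epsilon'=\epsilon(-1)^b$.

Let $f\in\cR$ be non-constant. Comparing the signs of $f'$ on the two sides of $\pm1$ shows that its order there has the parity of $\eta_\pm$. So, with a new numbering of the critical points,
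$$f'(z)=\epsilon' a(1+z)^{\eta_-}(1-z)^{\eta_+}\prod_{i=1}^b(z-c_i),$$
where $a>0$ and $-1=c_0\le c_1\le\dots\le c_{b+1}=1$. It follows that $\cR$ is compact. On the \emph{lap} $I_i=[c_i,c_{i+1}]$, which may be a point, $f$ has orientation $\epsilon_i=\epsilon(-1)^i$. As in \cite{MTr}, put $\zeta_i=\epsilon_{i-1}f(c_i)$. This also makes sense for the constant map.

\begin{lemma}\label{lem:V}
The map $f\mapsto\zeta$ is a homeomorphism from $\cR$ onto the convex set
$$V=\{\zeta\in I^b:\zeta_i+\zeta_{i+1}\ge0\text{ for }1\le i<b\}.$$
\end{lemma}
\begin{proof}
A point of $V$ prescribes the values $f(c_0),\dots,f(c_{b+1})$. If they are all equal, it corresponds to the constant map. Otherwise they prescribe which laps are points and the variation of $f$ on each of the others, and Lemma~\ref{lem:weight} gives exactly one $f$. A continuous bijection between compact metric spaces is a homeomorphism.
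\end{proof}

\section{Pulling back with free critical values}\label{sec:pull}

A \emph{pattern} is a permutation $\pi$ of $\{1,\dots,n\}$, where $n\ge1$. Let $\Delta$ be the convex set of configurations $-1=y_0<y_1<\dots<y_{n+1}=1$. We extend $\pi$ to the indices $0$ and $n+1$ according to the action of $\cP$ on $\pm1$.

A pair $(f,y)\in\cP\times\Delta$ is a \emph{marked map} with \emph{target} $x\in\Delta$ if $f(y_j)=x_{\pi(j)}$ for all $j$ and the following holds.
\begin{itemize}
\item[$(*)$] Whenever $0\le i\le n+1$, $1\le j\le n$ and $i\ne j$, there is $k\ge0$ such that the closed interval between $y_{\pi^k(i)}$ and $y_{\pi^k(j)}$ contains a critical point of $f$.
\end{itemize}
In particular $\deg f\ge2$.

Let $\cG$ be the group of quasiconformal homeomorphisms of $\C$ which commute with complex conjugation and fix $\pm1$. They are increasing on $\R$. Given $\psi\in\cG$ with Beltrami coefficient $\mu_\psi$, let $\tilde\psi\in\cG$ have coefficient $f^*\mu_\psi$, and put
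$$\psi\cdot(f,y)=\big(\psi\circ f\circ\tilde\psi^{-1},\ \tilde\psi(y)\big).$$
This is a marked map with target $\psi(x)$. The action preserves the degree, the type, and the position of the marked points relative to the real critical points.

Fix $x^*\in\Delta$. For a $\cG$-invariant set $A$ of marked maps, let $A^*$ consist of those with target $x^*$. Let $A^\fix$ consist of those with $x=y$, so that $y$ is a union of cycles of $f$.

\begin{proposition}\label{prop:pull}
Fix a pattern $\pi$, and let $B\subset A$ be invariant sets of marked maps.
\begin{enumerate}
\item On $A^\fix$ the gaps $y_{j+1}-y_j$ are bounded away from zero.
\item There are continuous maps of pairs $\alpha\colon(A^\fix,B^\fix)\to(A^*,B^*)$ and $\beta\colon(A^*,B^*)\to(A^\fix,B^\fix)$ such that $\beta\circ\alpha$ is homotopic to the identity as a map of pairs.
\end{enumerate}
In particular, if $A^*$ is contractible then so is $A^\fix$. If all four sets are compact and $A^*\setminus B^*$ is null, then $A^\fix\setminus B^\fix$ is null.
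\end{proposition}

\begin{proof}
{\bf Step 1: the iteration.} Let $Q(x)$ be the space of integrable holomorphic quadratic differentials on $\C\setminus\{x_0,\dots,x_{n+1}\}$, with the $L^1$ norm. A non-zero element has only simple poles and is $O(z^{-3})$ at infinity. So it has at least three poles in $\C$.

The elements of $\cG$ that send $x$ to $y$ lie in one isotopy class relative to $x$. By Teichm\"uller's theorem this class contains a unique map $\psi_{x,y}$ of least dilatation $e^{\delta}$, where $\delta=\delta(x,y)$. By uniqueness, $\psi_{x,y}\in\cG$. Its Beltrami coefficient is $\tanh(\delta/2)\,|q_0|/q_0$ with $q_0\in Q(x)$ of norm one. The number $\delta$ depends continuously on $(x,y)$, and so does $q_0$ when $x\ne y$. By continuity of solutions of the Beltrami equation, the action of $\psi_{x,y}$ on marked maps with target $x$ is continuous in all variables.

For a marked map with target $x$, define
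$$\Theta(f,y)=\psi_{x,y}\cdot(f,y).$$
This has target $y$. Thus the iterates $\Theta^m(f,y)=(f_m,x^{m+1})$ satisfy
$$f_m(x^{m+1}_j)=x^m_{\pi(j)},\qquad x^0=x,\quad x^1=y.$$

{\bf Step 2: marked points do not collide.} For a pair $(i,j)$ as in $(*)$, put $\ell_m(i,j)=\log(2/|x^m_i-x^m_j|)\ge0$. Let $\ell_m$ be the maximum over these pairs. On $I$, the derivatives $f'$ and $f''$ are bounded uniformly in $f\in\cP$. Hence there is a constant $C$ with
$$\ell_{m+1}(i,j)\le \ell_m(\pi i,\pi j)+C.$$
If there is a critical point of $f_m$ in the closed interval between $x^{m+1}_i$ and $x^{m+1}_j$, the length of the image is at most quadratic in the length of the interval. In that case
$$\ell_{m+1}(i,j)\le\tfrac12\ell_m(\pi i,\pi j)+C.$$
The pairs with this property do not depend on $m$. By $(*)$, every pair reaches one in fewer than $p=(n+2)^2$ steps. Therefore
$$\ell_{m+p}\le\tfrac12\ell_m+pC,$$
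and $\ell_m\le \ell_0+2pC$ for all $m$. If $x=y$, the sequence is constant and $\ell_0\le2pC$. This proves (1).

{\bf Step 3: contraction.} Consider the set $\mathcal K$ of $(f,y)$ with pattern $\pi$ for which all gaps of $x$ and $y$ are at least a given positive number and $f$ has a critical point in $I$. This set is compact. We claim that there is $\lambda<1$ such that, on $\mathcal K$,
\begin{equation}\label{eq:lambda}
\operatorname{Re}\int f^*\big(|q_0|/q_0\big)\,q\le\lambda
\end{equation}
for all $q_0\in Q(x)$ and $q\in Q(y)$ of norm one.

The left side is continuous on a compact set and is at most $1$. If it equals $1$, then $q/f^*q_0$ is positive almost everywhere, hence constant. Suppose this happens. Let $D=\deg f\ge2$ and choose three finite poles of $q_0$. They have $3D$ preimages counted with multiplicity, of which critical points account for at most $2(D-1)$. So they have at least $D+2\ge4$ simple preimages. Each of these is a pole of $q$, hence one of the $y_j$.

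Each of $x_1,\dots,x_n$ is the image of exactly one $y_j$, and $\pm1$ are together the image of two. So there are at most four such preimages. Equality forces $D=2$ and a pole with exactly one simple preimage. This is impossible for a quadratic polynomial, and \eqref{eq:lambda} follows.

We use the Reich--Strebel inequality \cite[Chapter 4]{GL}. It says that if a map with coefficient $\mu$ sends $y$ to $y'$, then the least dilatation in its isotopy class is at most
$$\sup_{q\in Q(y),\ \|q\|=1}\ \int\frac{\big|1+\mu q/|q|\big|^2}{1-|\mu|^2}\,|q|.$$
Apply this to $\tilde\psi_{x,y}$, which sends $x^1$ to $x^2$ and has $|\mu|=\tanh(\delta/2)$ almost everywhere. By \eqref{eq:lambda},
$$\delta(x^1,x^2)\le\log(\cosh\delta+\lambda\sinh\delta),\qquad \delta=\delta(x^0,x^1).$$
Since $\delta$ is bounded on $\mathcal K$, the right side is at most $\lambda'\delta$ for some $\lambda'<1$.

{\bf Step 4: convergence.} By Steps 2 and 3, $\delta(x^m,x^{m+1})$ decays geometrically, locally uniformly in the initial marked map. An element of $\cG$ of dilatation $e^\delta$ is $O(\delta)$-close to the identity in the spherical metric. So the successive compositions of the maps $\psi_{x^m,x^{m+1}}$ converge to an element of $\cG$, and so do those of their lifts.

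Hence $r=\lim\Theta^m$ exists and is continuous. It maps each $\cG$-orbit into itself and retracts $A$ onto $A^\fix$. Put $\alpha(f,y)=\psi_{y,x^*}\cdot(f,y)$ and $\beta=r|_{A^*}$. The required homotopy is
$$(t,(f,y))\mapsto r\big(\psi_{y,\,(1-t)y+tx^*}\cdot(f,y)\big).\qedhere$$
\end{proof}

\section{Isentropes in $\cR$ are acyclic}\label{sec:R}

If $b=0$ then $\cR$ is a point, so assume $b\ge1$. Call a periodic sequence in $\{0,\dots,b\}$ \emph{negative} if the product of the corresponding signs $\epsilon_i$ over a minimal period is $-1$.

Let $\Omega$ be a finite, non-empty, shift invariant set of negative sequences. Number them $1,\dots,n$ in the signed lexicographic order of kneading theory. Let $\pi$ be the shift and $i(j)$ the first symbol of the $j$-th sequence. Let $A$ be the set of marked maps with $f\in\cR$ and $y_j\in I_{i(j)}$ for $1\le j\le n$. Let $B\subset A$ consist of those for which some $y_j$ is an endpoint of $I_{i(j)}$. Both sets are invariant.

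Condition $(*)$ is automatic here. To see this, assign $-1$ to $I_0$ and $1$ to $I_b$. The itineraries of $\pm1$ are then eventually periodic, with positive sign over a minimal period. So any two indices as in $(*)$ are eventually assigned to different laps, and there is a critical point between such laps.

By Proposition~\ref{prop:pull}(1), $A^\fix$ and $B^\fix$ are compact. The points that follow a negative sequence for one period $p$ form an interval on which $f^p$ is decreasing. So $f$ determines $y$ on $A^\fix$, and we can regard
$$Z_\Omega=A^\fix\qquad\text{and}\qquad U_\Omega=A^\fix\setminus B^\fix$$
as subsets of $\cR$. The set $U_\Omega$ consists of the maps that realize every sequence in $\Omega$ by a cycle avoiding the critical points. It is open in $\cR$, and $U_\Omega\cap U_{\Omega'}=U_{\Omega\cup\Omega'}$.

\begin{lemma}\label{lem:U}
The set $U_\Omega$ is contractible and null.
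\end{lemma}
\begin{proof}
A point of $A^*$ is determined by $f$. A map $f\in\cR$ occurs exactly when $x^*_{\pi(j)}\in f(I_{i(j)})$ for $1\le j\le n$. Indeed, the resulting preimages $y_j$ are distinct because their images are, and they are correctly ordered by the choice of numbering.

Call a lap \emph{visited} if it is one of the $I_{i(j)}$. Let $\Gamma$ be the set of $i\in\{1,\dots,b\}$ for which $I_{i-1}$ or $I_i$ is visited. For $i\in\Gamma$ put
$$t_i=\max\{\epsilon_{i-1}x^*_{\pi(j)}: i(j)\in\{i-1,i\}\}\in(-1,1).$$
By Lemma~\ref{lem:V},
$$A^*\cong\{\zeta\in V:\zeta_i\ge t_i\text{ for all }i\in\Gamma\},$$
and $B^*$ is the union of the convex sets $F_i=A^*\cap\{\zeta_i=t_i\}$, $i\in\Gamma$. So $A^*$ and $A^*\setminus B^*$ are convex, and both contain $(1,\dots,1)$. By Proposition~\ref{prop:pull}, applied to $A\setminus B$, the set $U_\Omega$ is contractible. To see that it is null, it suffices by the same proposition to show that $B^*$ is contractible.

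Call $\{i,i+1\}\subset\Gamma$ a \emph{bad pair} if $t_i+t_{i+1}<0$. Setting the remaining coordinates equal to $1$, we see that a collection of the $F_i$ has a common point exactly when its index set contains no bad pair. So if some $i\in\Gamma$ belongs to no bad pair, the nerve of the $F_i$ is a cone and $B^*$ is contractible.

For a bad pair $\{i,i+1\}$, the lap $I_i$ is not visited, and so $I_{i-1}$ and $I_{i+1}$ are. Moreover, the inequality $t_i+t_{i+1}<0$ says that $\pi$ is monotone, with orientation $\epsilon_{i-1}$, on the indices assigned to these two laps.

Suppose that every element of $\Gamma$ belongs to a bad pair. Then $b\ge2$ is even, the visited laps are exactly $I_0,I_2,\dots,I_b$, and $\pi$ is monotone on $\{1,\dots,n\}$ with orientation $\epsilon$. If $\epsilon=1$, no sequence in $\Omega$ is negative. If $\epsilon=-1$, all periods are at most two. Being negative, every sequence is then a fixed point of the decreasing map $\pi$. So $n=1$, although at least two laps are visited. Both cases are contradictory.
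\end{proof}

\begin{proof}[Proof of Theorem A]
Let $h_0\ge0$ and $U=\{f\in\cR:h(f)>h_0\}$. We first show that each $f\in U$ satisfies $f\in U_\Omega\subset U$ for some $\Omega$.

Let $\Omega_k$ be the set of itineraries of the points counted by $\nu_1(f),\dots,\nu_k(f)$. These sequences are negative, and distinct points have distinct itineraries. For large $k$ the set $\Omega_k$ is non-empty and $f\in U_{\Omega_k}$. Suppose that $g$ belongs to all the nested compact sets $Z_{\Omega_k}$. Then $g^k$ has at least $\nu_k(f)$ fixed points in $(-1,1)$ with derivative at most $0$. So $\nu_k(f)\le\nu_k(g)+M(g)$ for all $k$, and $h(g)\ge h(f)$ by Lemma~\ref{lem:neg}. By compactness, $Z_{\Omega_k}\subset U$ for some $k$.

Thus $U$, if non-empty, is covered by countably many open sets $U_\Omega$, all of whose finite intersections are contractible and null. The nerve theorem shows that $U$ is contractible. Induction on finite unions, followed by passage to the increasing union, shows that $U$ is null. For $h_0<0$ the set $U$ is $\cR$, which is contractible.

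Let $J=[h_1,h_2]$ meet $h(\cR)$. Since $\cR$ is contractible and $\{h>h_2\}$ is null, the set $\{h\le h_2\}$ is acyclic. The set $\{h\ge h_1\}$ has a neighbourhood basis of contractible sets $\{h>t\}$, $t<h_1$, so it is acyclic too. These two closed sets cover $\cR$. By Mayer--Vietoris their intersection is acyclic.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

\subsection{Maps with superattracting cycles}
For a pattern $\pi$, let $A_\pi$ be the set of marked maps for which every cycle of $\pi$ in $\{1,\dots,n\}$ contains an index $j$ with $f'(y_j)=0$. Again $(*)$ is automatic. Let $B_\pi\subset A_\pi$ be defined by $f\in\cR$. The sets $A_\pi^\fix$ and $B_\pi^\fix$ are compact by Proposition~\ref{prop:pull}(1). The sets $A_\pi^*$ and $B_\pi^*$ are compact because points with the distinct prescribed images cannot collide.

\begin{lemma}\label{lem:flat}
The sets $\cP\setminus\cR$ and $A_\pi^\fix\setminus B_\pi^\fix$ are null.
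\end{lemma}
\begin{proof}
The first is null because $\cP$ and $\cR$ are compact and contractible. For the second it suffices to show that $A_\pi^*\setminus B_\pi^*$ is null.

Partition this set according to the type of $f$. By \eqref{eq:chi}, the map
$$(f_{v,u},y)\mapsto\big((f_{v,1},\chi_{v,u}(y)),\,u\big)$$
identifies each part with the product of a locally compact space and $\mathcal U$. So each part is null, by \eqref{eq:half}.

In a limit, the total multiplicity of the critical points in $I$ cannot decrease. If it stays the same, the number of distinct critical points in $(-1,1)$ cannot increase. If both stay the same, so does the type. Hence there is a finite filtration by closed sets whose successive differences are disjoint unions of relatively clopen parts. The lemma follows.
\end{proof}

Fix $N\ge1$. For $f\in\cP$, let $\gamma(f)\le d-1$ be the number of superattracting cycles in $(-1,1)$ of period at most $N$. Let $S_\pi$ be the set of $f$ for which the union of these cycles has pattern $\pi$. We allow the empty pattern, with $A^\fix_\emptyset=\cP$ and $B^\fix_\emptyset=\cR$. Only finitely many patterns are relevant, namely those with at most $d-1$ cycles, all of length at most $N$.

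Compactness of the sets $A^\fix_\pi$ has three consequences. The sets $\{\gamma\ge k\}$ are closed. Each $S_\pi$ is clopen in the corresponding set $\{\gamma=k\}$. Finally, the cycles in question vary continuously on $S_\pi$.

\begin{lemma}\label{lem:S}
Each set $S_\pi\setminus\cR$ is null.
\end{lemma}
\begin{proof}
We use downward induction on the number $k$ of cycles of $\pi$. The part of $A_\pi^\fix\setminus B_\pi^\fix$ over $S_{\pi'}$ is a disjoint union of copies of $S_{\pi'}\setminus\cR$, one for each union of cycles of $\pi'$ that has pattern $\pi$. By induction and the filtration by $\gamma$, the closed part over $\{\gamma>k\}$ is null. Its complement is $S_\pi\setminus\cR$, which is therefore null by Lemma~\ref{lem:flat}.
\end{proof}

\subsection{The isentropes in $\cP$}
Fix $f\in\cP$ and $k\ge1$, and let $g\in\cP$ be close to $f$. A fixed point of $f^k$ with derivative at most $0$ has a unique continuation for $g^k$. If it is an endpoint of $I$, the continuation is that same endpoint. All other fixed points of $g^k$ have positive derivative. Therefore
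\begin{equation}\label{eq:semi}
\nu_k(f)\le\nu_k(g)\le\nu_k(f)+M(f).
\end{equation}
If $k\le N$ and $f,g\in S_\pi$, the superattracting fixed points of $f^k$ in $(-1,1)$ remain superattracting. So $\nu_1,\dots,\nu_N$ are locally constant on $S_\pi$.

An \emph{$N$-piece} is a non-empty subset of some $S_\pi$ obtained by prescribing the values of $\nu_1,\dots,\nu_N$. The $N$-pieces form a finite partition of $\cP$, which is refined as $N$ grows. Each piece is clopen in its $S_\pi$, so its part outside $\cR$ is null.

Let $\omega_N$ be the largest oscillation of $h$ on an $N$-piece. We claim that $\omega_N\to0$. Suppose that $f_N$ and $g_N$ lie in the same $N$-piece and converge along a subsequence to $f$ and $g$. By \eqref{eq:semi}, $\nu_k(f)\le\nu_k(g)+M(g)$ for every $k$, and likewise with $f$ and $g$ exchanged. So $h(f)=h(g)$ by Lemma~\ref{lem:neg}. The claim follows from continuity of $h$.

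\begin{proof}[Proof of part (2) of the Main Theorem]
Let $X=\{f\in\cP:h(f)\in J\}$, and let $K_N$ be the smallest closed union of $N$-pieces containing $X$. To construct $K_N$, start with the pieces that meet $X$, and repeatedly add those that meet the closure of a piece already taken. A piece can meet the closure of a different piece only if it has larger $\gamma$. So each piece in $K_N$ is linked to $X$ by a chain of at most $d$ pieces. It follows that $h(K_N)$ lies within $d\,\omega_N$ of $J$. Thus the sets $K_N$ decrease to $X$.

Filtering by $\gamma$ shows that $K_N\setminus\cR$ is null. Hence
$$H^*(X,X\cap\cR)=\varinjlim H^*(K_N,K_N\cap\cR)=0.$$
So $X$ has the same cohomology as $X\cap\cR$, and Theorem A applies.
\end{proof}

\subsection{The isentropes in $\Pol$}
It remains to discard the maps of lower degree. We use the stretching deformation of Branner \& Hubbard \cite{BH}. To avoid questions about its continuity in $f$, we replace it by a map with connected values.

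For $f\in\Pol$, let $G_f$ be the Green function of the filled Julia set and $G(f)$ its largest value at a critical point. Both depend continuously on $f$, and the monic centred polynomials of degree $d$ with $G\le1$ form a compact set \cite{BH}.

\begin{proof}[Proof of part (1) of the Main Theorem]
{\bf Step 1.} Let $f_*$ be the unique map of degree at most one in $\cP$. We claim that
$$\mathcal C=\{f\in\Pol:G(f)\le1\}\cup\{f_*\}$$
is compact. Write $f=L^{-1}\circ P\circ L$, where $P$ is monic and centred, $L(z)=\alpha z+\beta$, and $\alpha^{d-1}$ is the leading coefficient of $f$. If $G(f)\le1$, then $P$ lies in a compact set. Also $L(I)$ lies in the filled Julia set of $P$, so it is uniformly bounded. If the leading coefficient tends to zero, then $f''=\alpha P''\circ L\to0$ on $I$, and so $f\to f_*$. This proves the claim.

Near $f_*$ all maps are monotone or contracting on $I$. So $h=0$ on a convex neighbourhood $W$ of $f_*$ in $\cP$.

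{\bf Step 2.} For $f\in\Pol$ let $t=1/\max(1,G(f))$. On the basin of infinity put
$$\mu_f=\frac{t-1}{t+1}\,\frac{\bar\partial G_f}{\partial G_f}.$$
Let $D(f)$ be the set of maps $\phi\circ f\circ\phi^{-1}$, where $\phi\in\cG$ has an $f$-invariant Beltrami coefficient which equals $\mu_f$ on the basin and has norm at most $(1-t)/(1+t)$. Such a conjugacy multiplies the Green function by $t$, so $D(f)\subset\mathcal C\cap\Pol$.

The permitted coefficients form a non-empty convex set, so $D(f)$ is connected. Scaling a coefficient to zero joins $D(f)$ to $f$ by a path in $\Pol$ of constant entropy.

If $f_k\to f$ in $\Pol$ and $g_k\in D(f_k)$, then a subsequence of the $g_k$ converges to an element of $D(f)$. Indeed, a subsequence of the conjugacies converges to some $\phi\in\cG$ satisfying the required bound. Its coefficient is $f$-invariant, since $\phi\circ f\circ\phi^{-1}$ is a polynomial. It equals $\mu_f$ on the basin, since $\mu_{f_k}\to\mu_f$ almost everywhere there.

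{\bf Step 3.} Suppose that $\{f\in\Pol:h(f)=h_0\}$ is the disjoint union of non-empty relatively closed sets $X_1$ and $X_2$. Consider the sets $X_i\cap\mathcal C$. If $h_0=0$, add $f_*$ to the one for which $X_i$ contains the convex set $W\cap\Pol$. We obtain a partition of $\mathcal C\cap\{h=h_0\}$ into two compact sets. For small $\eta>0$, it extends to a partition of $\mathcal C\cap\{|h-h_0|\le\eta\}$ into compact sets $Y_1$ and $Y_2$.

Let $O=\{f\in\cP:|h(f)-h_0|<\eta\}$. For $f\in O\cap\Pol$, the set $D(f)$ lies in one of the $Y_i$. By Step 2 the index $i$ is a locally constant function of $f$, and it equals $i$ on $X_i$.

On the other hand, by part (2), $X_1\cup X_2$ lies in one component $O'$ of $O$. The set $O'$ is open in $\cP$, and $\Pol$ is a dense convex subset of $\cP$. So $O'\cap\Pol$ is connected, which is a contradiction.
\end{proof}

\section{Cubic isentropes need not be path connected}\label{sec:cubic}

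Fix $n\ge3$, put $s=s_n$, and let $X=\{f\in P^2_-:h(f)=\log s\}$. One checks that $2<s<2.3$. The polynomial $z^{n+1}-2z^n-2z+2$ is irreducible by Eisenstein's criterion, and besides $s$ it has a root in $(0,1)$. So no positive power of $s$ is rational. In particular,
\begin{equation}\label{eq:irr}
\log2/\log s\ \text{ is irrational.}
\end{equation}

\subsection{The piecewise linear model}
As in \cite{K}, we project the isentrope to a family of maps of constant slope. Put
$$q_a(z)=a+\begin{cases}s|z|&\text{for }z\le1,\\ s(2-z)&\text{for }z\ge1.\end{cases}$$
Let $f\in X$ have turning points $c_1<c_2$. By the theorem of Parry and Milnor \& Thurston \cite[Section 7]{MT}, $f$ is semi-conjugate, lap by lap, to a map of slope $\pm s$. The middle lap cannot collapse, since the model would then be monotone. After normalizing, we obtain $a\in\R$ and a continuous non-decreasing map $\phi\colon I\to\R$ with
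$$\phi(c_1)=0,\qquad\phi(c_2)=1,\qquad\phi\circ f=q_a\circ\phi.$$

\begin{lemma}\label{lem:a}
The number $a=a(f)$ and the map $\phi=\phi_f$ are unique. The functions $a(f)$ and $\phi_f(z)$ are continuous on $X$ and $X\times I$ respectively. The function $a$ takes both signs on $X$.
\end{lemma}
\begin{proof}
Let $\omega\in\{0,1,2\}^{\mathbb N}$ be any sequence with $f^k(z)\in I_{\omega_k}$ for all $k$. On $\phi(I_i)$ we have $q_a(\xi)=a+\epsilon_is\xi+\beta_i$, where $(\beta_0,\beta_1,\beta_2)=(0,0,2s)$. Since $\phi$ is bounded, solving backwards gives
$$\phi(z)=-\sum_{k\ge0}\epsilon_{\omega_0}\cdots\epsilon_{\omega_k}\,\frac{a+\beta_{\omega_k}}{s^{k+1}}=aA(\omega)+B(\omega).$$
Here $A$ and $B$ are continuous, and $|A|\le1/(s-1)<1$. For $z=f(c_1)$ we have $\phi(z)=a$, so $a=B(\omega)/(1-A(\omega))$. This proves uniqueness. Continuity follows because the triples $(f,z,\omega)$ form a closed set and the space of sequences is compact.

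The map $q_0$ exchanges the points $-2s/(s^2-1)$ and $2s^2/(s^2-1)$. The latter exceeds $s=q_0(1)$, since $s<1+\sqrt2$. So for small $|a|$, the map $q_a$ preserves an interval and exchanges its endpoints. As $s>2$, it has no wandering intervals and no periodic attractors. For a turning point $c$ and $k\ge1$, the piecewise linear function $a\mapsto q_a^k(c)$ has slopes of modulus at least $1$. So for all but countably many $a$, no turning point is periodic.

The fullness theorem \cite[Theorem II.4.1]{MS} says that a $b$-modal map which preserves the boundary, and has no wandering intervals, periodic attractors or periodic turning points, is conjugate to a map in $P^b_\epsilon$. So for these $a$, the map $q_a$ is conjugate to some $f\in X$, and $a(f)=a$.
\end{proof}

The $q_0$-orbit of $1$ is
$$1\mapsto s\mapsto s(2-s)\mapsto s^2(s-2)\mapsto\dots\mapsto s^{n-1}(s-2)=2-\tfrac2s\mapsto2\mapsto0.$$
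It first meets a turning point at time $n+2$. Put $e=a/(s-1)$. In the coordinate $\lambda=z+e$, the three branches of $q_a$ are $s(2e-\lambda)$, $s\lambda$ and $s(2+2e-\lambda)$. For small $a>0$, the orbit of $1$ follows the same branches as above. Its $\lambda$-coordinates at times $n$, $n+1$ and $n+2$ are
$$(2-\tfrac2s)(1+e)+2s^{n-2}e,\qquad 2(1+e)-2s^{n-1}e,\qquad 2s^ne.$$
Also $q_a^n(0)+e=s^ne$. Hence
\begin{equation}\label{eq:ratio}
q_a^{n+2}(1)+e=2\,\big(q_a^n(0)+e\big).
\end{equation}

\subsection{The proof of Theorem B}
Suppose that $X$ is path connected. Take a path from a map with $a<0$ to one with $a>0$, and consider the last time at which $a=0$. This gives a path $f_t\in X$, defined for small $t\ge0$, with $a(f_0)=0$ and $a(f_t)>0$ for $t>0$. Write $\phi_t=\phi_{f_t}$ and $w_t=f_t-\mathrm{id}$.

{\bf Step 1: $f_0$ has a saddle-node.} For $t>0$ we have $w_t>0$ on the middle lap, because $q_a(z)>z$ on $[0,1]$. So $w_0\ge0$ on the middle lap of $f_0$.

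Let $p=\max\phi_0^{-1}(0)\in[c_1,c_2)$. Since $\phi_0(f_0(p))=0$, we have $f_0(p)\le p$, so $p$ is fixed. If $p=c_1$, then $w_0<0$ just to the right of $p$, which is impossible. So $p$ is a multiple zero of $w_0$. The cubic $w_0$ has another zero in $(c_2,1)$. Therefore $w_0>0$ on $[c_1,c_2]\setminus\{p\}$, and the orbit of $c_1$ increases to $p$.

Put $x_t=f_t^n(c_1)$, $y_t=f_t^{n+2}(c_2)$ and $\Lambda_t=\phi_t+a(f_t)/(s-1)$. For small $t>0$ both points lie in the middle lap, where $\Lambda_t\circ f_t=s\Lambda_t$. By \eqref{eq:ratio},
\begin{equation}\label{eq:two}
\Lambda_t(y_t)=2\Lambda_t(x_t).
\end{equation}
Since $1<2<s$, this gives $x_t<y_t<f_t(x_t)$. In the limit, $c_1<x_0\le y_0\le f_0(x_0)<p$.

{\bf Step 2: a time coordinate.} Let $\tau_t(x,y)=\int_x^y dz/w_t(z)$. For $z$ near $p$ and small $t$, Taylor's formula gives $w_t(f_t(z))=w_t(z)f_t'(z)\,e^{O(w_t(z))}$. Along an orbit segment that stays within $\delta$ of $p$, the values of $w_t$ at all but the last point add up to at most $2\delta$. So if $[x,y]$ and its first $k$ images stay within $\delta$ of $p$, and avoid $p$ when $t=0$, then
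\begin{equation}\label{eq:dist}
\tau_t(f_t^k(x),f_t^k(y))=e^{O(\delta)}\,\tau_t(x,y),
\end{equation}
uniformly in $k$ and $t$. In particular, the limit
$$\theta=\lim_{m\to\infty}\tau_0(f_0^m(x_0),f_0^m(y_0))\ge0$$
exists.

Fix $z_*>p$ close to $p$, and let $g$ be the inverse branch of $f_0$ that fixes $p$. By \eqref{eq:dist},
$$T(z)=\lim_{m\to\infty}\tau_0(g^m(z_*),g^m(z))$$
defines an increasing homeomorphism from $(p,z_*]$ onto $(-\infty,0]$. Since $w_0'(p)=0$, we have $\tau_0(z,f_0(z))\to1$ as $z\downarrow p$. So $T\circ f_0=T+1$ near $p$. This is the real Fatou coordinate.

{\bf Step 3: passing through the saddle-node.} Take any $z>p$ with $f_0(z)<z_*$. The orbit of $x_0$ stays below $p$, whereas for $t>0$ the orbit of $x_t$ eventually passes $z$. For large $k$, let $t_k$ be the least $t$ with $\max_{i\le k}f_t^i(x_t)\ge z$. Then $t_k>0$ and $t_k\to0$. For $t=t_k$, the orbit of $x_t$ increases in the middle lap until $f_t^k(x_t)=z$.

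The points $f_{t_k}^k(y_{t_k})$ lie in $[z,f_{t_k}(z)]$. Along a subsequence they converge to some $z'\in[z,f_0(z)]$. By \eqref{eq:two} and Lemma~\ref{lem:a},
$$\phi_0(z')=2\phi_0(z).$$
Fix a large $m$, apply \eqref{eq:dist} to $f_{t_k}$ between the times $m$ and $k-m$, and let $k\to\infty$. We obtain
$$\tau_0(g^m(z),g^m(z'))=e^{O(\delta_m)}\,\tau_0(f_0^m(x_0),f_0^m(y_0)),$$
where $\delta_m\to0$. Letting $m\to\infty$ gives $T(z')=T(z)+\theta$.

{\bf Step 4: the contradiction.} The continuous function $F=\log\phi_0\circ T^{-1}$ thus satisfies, for all sufficiently negative $r$,
$$F(r+1)=F(r)+\log s,\qquad F(r+\theta)=F(r)+\log2.$$
By the first relation, $F(r)-r\log s$ is periodic, hence bounded. The second then forces $\theta=\log2/\log s$ and shows that $\theta$ is another period. By \eqref{eq:irr}, $F(r)-r\log s$ is constant. So $\phi_0$ is strictly increasing on a right neighbourhood of $p$.

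For large $j$, this neighbourhood contains a point $z$ with $\phi_0(z)=2s^{-j}$. The map $q_0^{j+1}$ is a local homeomorphism at $2s^{-j}$ and sends this point to $0$. So $\phi_0\circ f_0^{j+1}=q_0^{j+1}\circ\phi_0$ takes both signs in every neighbourhood of $z$. But $\phi_0=0$ on $[c_1,p]$. Hence $f_0^{j+1}$ maps every neighbourhood of $z$ over the non-degenerate interval $[c_1,p]$, contradicting continuity.

So $X$ is not path connected, and therefore not contractible. A cubic map of entropy greater than $\log2$ has two turning points in $(-1,1)$. So $X$ is also an isentrope of the corresponding space $\cP$, and by the Main Theorem it is compact and connected. A locally connected metric continuum is path connected, so $X$ is not locally connected. \qed

\end{document}
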